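# Hyperkähler carpets

Claude

*Autonomous unpublished manuscript*

**Introduction**
**1. Hyperkähler carpets**
**2. The equations of a hyperkähler carpet**
**3. Smoothings of hyperkähler carpets**
**4. The Hilbert scheme near the point of a hyperkähler carpet**

## Introduction

This article is about a degeneration of polarized hyperkähler fourfolds. Gallego and Purnaprajna [GP] showed that embedded K3 surfaces which approach a hyperelliptic one collapse onto a *K3 carpet*, a double structure on a rational normal scroll. They proved that each scroll carries a single carpet, that carpets are smoothable, and that the balanced ones are smooth points of the Hilbert scheme. A carpet has explicit equations and many symmetries, so it can stand in for the general K3 surface in a computation. This is how Raicu and Sam [RS] prove the generic case of Green's conjecture. The tangent developable of the rational normal curve plays the same role in [AFPRW].

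For hyperkähler fourfolds, whose general projective models are known in only a few degrees, we construct such a stand-in in every degree from 4 on. It answers the question: what becomes of the embedded model of a hyperkähler fourfold when the polarization acquires a fixed divisor?

Let $d\ge 3$, and let $\tau\subset\mathbf P^N$ be the variety of ternary forms $u^{d-1}w$ with $u,w$ linear. This is the tangent variety of the $d$-th Veronese surface.

**Main Theorem.** *There is a unique subscheme $Y\subset \mathbf P^N$ supported on $\tau$ in which the ideal of $\tau$ is isomorphic to the dualizing sheaf of $\tau$. It has the following properties.*

1. *$Y$ is Gorenstein, $\omega_Y\simeq\mathcal O_Y$, and $h^i(\mathcal O_Y)=1,0,1,0,1$ for $i=0,\dots,4$.*
2. *$Y$ is a flat limit of smooth hyperkähler fourfolds of $K3^{[2]}$ type, polarized with square $2d-2$ and divisibility $1$. The homogeneous coordinate rings also form a flat family.*
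3. *The Hilbert scheme is smooth at $Y$. The normal space to the projective orbit of $Y$ is the space of plane sextics, whatever the value of $d$.*
4. *If $d\ge5$, the homogeneous ideal of $Y$ is generated by the quadrics containing $\tau$.*

We call $Y$ a *hyperkähler carpet*. As a first application, the theorems of Noether and Petri hold for these fourfolds in exactly the degrees in which they hold for general K3 surfaces.

**Corollary.** *Let $(X,L)$ be a general polarized fourfold of $K3^{[2]}$ type and divisibility $1$. Then $L$ embeds $X$ as a projectively normal variety if and only if $q(L)\ge4$. In that case the ideal of $X$ is generated by quadrics if and only if $q(L)\ge 8$.*

Several pieces of this picture have appeared before.

- For $d=2$ the variety $\tau$ is the discriminant cubic in $\mathbf P^5$, whose double occurs in O'Grady's work on EPW sextics [OG, §7.2].
- Debarre, Han, O'Grady and Voisin [DHOV] studied highly symmetric degenerations of fourfolds of square 22 and divisibility 2.
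- Polarizations with a fixed divisor were classified by Rieß [R].
- Oeding and Raicu [OR] determined the coordinate ring and the equations of $\tau$, and we rely on their results. They found that quadrics do not suffice to generate its ideal. Part 4 identifies the scheme which the quadrics define.
- Squares 4 and 6 of the Corollary are treated, with finer information, by Ríos Ortiz, Rojas and Song [ROS, Theorem E]. They suggest that the syzygies of these fourfolds may follow those of K3 surfaces.
- For very ampleness see [D], and for projective normality of multiples of a polarization see [MR].

We do not treat higher syzygies or polarizations of divisibility 2.

Section 1 constructs the carpet and describes it along the Veronese surface, where it is not a ribbon. Section 2 finds its equations. Section 3 shows that it is a limit: a computation with a theta function on one fiber of a Lagrangian fibration shows that the limit contains $Y$, and Riemann–Roch leaves room for nothing more. Section 4 computes the tangent space to the Hilbert scheme.

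## 1. Hyperkähler carpets

**Conventions.** We work over $\mathbf C$. Fix a vector space $U$ of dimension 3 and an integer $d\geq3$, and put $e=d-1$. Let $P$ be the plane of lines in $U$, let $V=H^0(\mathcal O_P(d))$ and $S=\operatorname{Sym}V$, and let $\mathbf P^N=\operatorname{Proj}S$. We write $S_\lambda$ for the Schur module $S_\lambda U^*$.

Elements of $V^*=\operatorname{Sym}^dU$ are regarded both as forms and as functionals on $V$. The subspace $u^{d-k}\operatorname{Sym}^kU$ consists of the functionals which depend only on the $k$-jet at $u$. We denote by $N_k\subset V\otimes\mathcal O_P$ the bundle whose fiber at $u$ consists of the forms vanishing to order $k$ at $u$.

The variety $\tau$ is the image of
$$\nu:P\times P\to\mathbf P^N,\qquad (u,w)\mapsto u^{d-1}w .$$
This map is injective, and $\nu^*\mathcal O(1)=\mathcal O(e,1)$. Along the diagonal $\Delta$ its differential has rank 2, and $Z=\nu(\Delta)$ is the Veronese surface. Off $\Delta$ it is an immersion, with affine tangent space
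$$T_{u,w}=u^{d-2}(uU+wU),$$
a hyperplane of $u^{d-2}\operatorname{Sym}^2U$. We identify $\tau^\circ=\tau\setminus Z$ with $P\times P\setminus\Delta$. Put $\omega=\mathcal O(-3,-3)$, so that $\nu_*\omega$ is the dualizing sheaf of $\tau$.

**Theorem 1.1** ([OR], the main theorems and the Corollary of their Introduction). *For $m\ge1$,*
$$(S/I(\tau))_m=\bigoplus_{0\le i\le m,\ i\ne1}S_{(md-i,\,i)}.$$
*If $d\ge5$, the minimal generators of $I(\tau)$ are the quadrics $S_{(2d-k,k)}$, with $k$ even and $4\le k\le d$, and one copy of $S_{(3d-4,2,2)}$ in degree 3.*

(1.2) For $s\in H^0(\mathcal O(me,m))$ put
$$\delta s=(\partial_us-e\,\partial_ws)|_\Delta .$$
By Euler's formula, $\delta s$ lies in $H^0(\Omega_P(md))=S_{(md-1,1)}$. The map $\delta$ is a derivation which kills $\nu^*V$. On sections vanishing along $\Delta$ it is a nonzero multiple of the normal derivative. Since $H^0(\mathcal O(me,m))=\bigoplus_{i=0}^mS_{(md-i,i)}$, Theorem 1.1 says that $\ker\delta$ is the coordinate ring of $\tau$. Hence there is an exact sequence
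$$0\to\mathcal O_\tau\to\nu_*\mathcal O_{P\times P}\to\Omega_Z\to0.\tag{1.2.1}$$

**Definition 1.3.** A *hyperkähler carpet* is a subscheme $Y\subset\mathbf P^N$ supported on $\tau$ such that the ideal sheaf of $\tau$ in $Y$ is isomorphic to $\nu_*\omega$.

**Theorem 1.4.** *There is a unique hyperkähler carpet $Y$. For $m\ge1$,*
$$\dim (S/I(Y))_m=\binom{em^2+3}{2}.$$

Before the proof we study the graded $S$-module of $\nu_*\omega$,
$$W=\bigoplus_{m\ge3}H^0(P\times P,\mathcal O(me-3,m-3)).$$

**Lemma 1.5.** *The module $W$ is generated by $W_3=H^0(\mathcal O_P(3d-6))$. If $d\ge4$, its relations are generated by $H^0(N_2(3d-6))\subset W_3\otimes V$.*

*Proof.* Put $J=(V\otimes \mathcal O_P)/N_2=U^*\otimes\mathcal O_P(d-1)$. Then $W_{3+j}=H^0(\operatorname{Sym}^jJ(3d-6))$, and these bundles have no higher cohomology. The complex $\bigwedge^{n-\bullet}V\otimes\operatorname{Sym}^\bullet J$ resolves $\bigwedge^nN_2$, so
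$$\operatorname{Tor}^S_p(W,\mathbf C)_{3+p+i}=H^i\bigl(P,\textstyle\bigwedge^{p+i}N_2\otimes\mathcal O(3d-6)\bigr).$$

The map $V\otimes U^*\to H^0(J(1))$ is an isomorphism, because it is nonzero on both irreducible summands. Thus $H^1(N_2(1))=0$. Also $H^2(N_2)=H^1(J)=0$. So $N_2$ is 2-regular and $\bigwedge^nN_2$ is $2n$-regular. The groups above therefore vanish for $i=1,2$ as soon as $3d-6\ge2p+2$. Take $p=0$ and $p=1$. $\square$

*Proof of Theorem 1.4.* The inclusion $T_{u,w}\subset u^{d-2}\operatorname{Sym}^2U$ gives an exact sequence for the normal bundle of $\tau^\circ$:
$$0\to\mathcal O(3,3)\to\mathcal N_{\tau^\circ}\to N_3^*(d-1)\boxtimes\mathcal O(1)\to0.\tag{1.4.1}$$
Since $\Delta$ has codimension 2,
$$H^0\bigl(\tau^\circ,N_3^*(d-4)\boxtimes\mathcal O(-2)\bigr)=0.\tag{1.4.2}$$
It follows that $\operatorname{Hom}(\mathcal I_\tau,\nu_*\omega)=H^0(\mathcal N_{\tau^\circ}\otimes\omega)$ has dimension one. This proves uniqueness, as in [GP, §1].

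A generator is the map $\varepsilon:I(\tau)\to W$ defined by
$$dF_{u^{d-1}w}(u^{d-2}n^2)=\det(u,w,n)^2\,\varepsilon(F)(u,w),\qquad n\in U.$$
For existence we must show that $\varepsilon$ is onto.

Fix an affine chart $\mathbf C^2\subset P$. An element of $V^{\otimes m}$ is then a polynomial $\Phi(p_1,\dots,p_m)$ of degree at most $d$ in each $p_i\in\mathbf C^2$. Its image in $S_m$ is the function $f\mapsto f^{\otimes m}(\Phi)$. Put
$$[123]=\det(p_2-p_1,\,p_3-p_1),$$
and let $F_G\in S_3$ be the image of $[123]^2G$, where $G$ has degree at most $d-2$ in each point.

The polynomial $[123]^2G$ vanishes to order 4 on the small diagonal, while points of $\tau$ are functionals of order at most 1. So $F_G\in I(\tau)$. At the triple $(u+s_1n,\,u+s_2\xi,\,u+s_3\xi)$ we have $[123]=s_1(s_3-s_2)\det(\xi,n)$. Hence the derivative of $F_G$ at the functional $\mathrm{ev}_u+\partial_\xi$, in the direction $\partial_n^2$, is $-12\det(\xi,n)^2G(u,u,u)$. Up to a fixed nonzero constant,
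$$\varepsilon(F_G)=G(u,u,u).\tag{1.4.3}$$
Thus the image of $\varepsilon$ contains $W_3$, and $\varepsilon$ is onto by Lemma 1.5.

The carpet is defined by the saturated ideal $I(Y)=\ker\varepsilon$. By (1.2), its Hilbert function for $m\geq1$ is
$$\binom{em+2}2\binom{m+2}2-(m^2d^2-1)+\binom{em-1}2\binom{m-1}2=\binom{em^2+3}2.\qquad\square$$

(1.6) Away from $Z$, the carpet is the ribbon on $\tau^\circ$ with affine tangent spaces $u^{d-2}\operatorname{Sym}^2U$. We now describe it along $Z$.

Regard $V$ as the space of polynomials of degree at most $d$ on a chart $\mathbf C^2\subset P$, and consider the functionals $f$ with $f(1)=1$. As the chart varies, these affine spaces cover $\mathbf P^N$. Translations of $\mathbf C^2$ identify the corresponding open set of $Y$ with $\mathbf C^2\times\Gamma$, where $\Gamma$ is cut out by requiring $f$ to kill the linear forms.

The restriction of $f$ to the homogeneous polynomials of degree $k$ is a binary form of degree $k$ in dual variables $y_1,y_2$. We divide it by $(-1)^k(1-k)$ and call the result $f_k$, for $2\le k\le d$. For the functional $\mathrm{ev}_u+\partial_\xi+\epsilon\,\partial_n^2$, with $u=-\xi$ and $\epsilon^2=0$, one finds
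$$f_k=\xi^k-k\epsilon\,\xi^{k-2}n^2=(\xi^2-2\epsilon n^2)^{k/2},\qquad \xi=\xi_1y_1+\xi_2y_2 .$$
Let $D$ be the determinant of the quadratic form $f_2$, and let $\Gamma^\circ=\Gamma\setminus\{0\}$. We see that $f_2$ makes $\Gamma^\circ$ an étale double cover of $\{D^2=0\}\setminus\{0\}\subset\mathbf C^3$, and that $f_k=f_2^{k/2}$ on it.

The coordinate ring $R$ of $\Gamma$ carries an action of $GL_2$, and is graded with $\deg\xi_i=1$ and $\deg D=4$. Its reduction is $\mathbf C\oplus\mathbf C[\xi]_{\ge2}$, and its nilradical is $D\,\mathbf C[\xi]$ by Definition 1.3. So, as representations of $SL_2$,
$$R_1=0,\qquad R_k=\mathbf C[\xi]_k\oplus D\,\mathbf C[\xi]_{k-4}\quad(k\ne1).\tag{1.6.1}$$

The double cover extends to the formal neighborhood of the punctured cone $\{D=0\}$. Call this formal threefold $\widehat K$. On its chart $\xi_i\ne0$ we have coordinates $(\xi^{(i)},D)$, determined by
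$$f_2=\xi^2+D\,y_j^2/\xi_i^2,\qquad \xi=\xi^{(i)},\quad\{i,j\}=\{1,2\}.$$
On this chart the cubic $c^{(i)}=\xi^3+\frac32D\,\xi\,y_j^2/\xi_i^2$ extends $f_3$. Comparing the binomial expansions of $f_2^{1/2}$ and of $f_2^{3/2}$ in the two charts gives
$$\xi^{(1)}-\xi^{(2)}\equiv\frac D2\Bigl(\frac{y_1}{\xi_1\xi_2^2}-\frac{y_2}{\xi_1^2\xi_2}\Bigr)\pmod{D^2},\tag{1.6.2}$$
$$c^{(1)}-c^{(2)}\equiv\frac{3D^2}8\Bigl(\frac{y_1^3}{\xi_1\xi_2^4}-\frac{y_1^2y_2}{\xi_1^2\xi_2^3}+\frac{y_1y_2^2}{\xi_1^3\xi_2^2}-\frac{y_2^3}{\xi_1^4\xi_2}\Bigr)\pmod{D^3}.\tag{1.6.3}$$

**Lemma 1.7.** *We have $R=H^0(\mathcal O_{\Gamma^\circ})$. The kernel of $H^1(D\,\mathcal O_{\Gamma^\circ})\to H^1(\mathcal O_{\Gamma^\circ})$ lies in degree 1.*

*Proof.* The group $H^1(D\,\mathcal O_{\Gamma^\circ})$ has the basis $D\,\xi_1^{-a}\xi_2^{-b}$, with $a,b\geq1$. Consider the coboundary map from $\mathbf C[\xi]=H^0(\mathcal O_{\Gamma^\circ_{\rm red}})$ to this group. It vanishes in degrees other than 1, because those elements lift to $R$. It is injective in degree 1 by (1.6.2). Both statements follow. $\square$

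**Theorem 1.8.** *The carpet $Y$ is Gorenstein with trivial dualizing sheaf, and $h^i(\mathcal O_Y)=1,0,1,0,1$ for $i=0,\dots,4$.*

*Proof.* The cohomology is read off from (1.2.1) and from
$$0\to\nu_*\omega\to\mathcal O_Y\to\mathcal O_\tau\to0 .$$
By Lemma 1.7 the ring $R$ has depth 2, so $Y$ is Cohen–Macaulay.

Let $c=N-4$. By (1.2.1),
$$\mathcal Ext^{c+1}(\mathcal O_\tau,\omega_{\mathbf P^N})=T_Z\otimes\omega_Z\simeq\Omega_Z.$$
Dualizing the sequence for $\mathcal O_Y$ therefore gives
$$0\to\nu_*\omega\to\omega_Y\to\nu_*\mathcal O_{P\times P}\to\Omega_Z\to0.$$
Since $H^0(\Omega_Z)=0$ and $H^1(\nu_*\omega)=0$, the section $1$ lifts to $\omega_Y$. Away from $Z$ the sheaf $\omega_Y$ is invertible, and this lift generates it. Both $\mathcal O_Y$ and $\omega_Y$ are Cohen–Macaulay, and $Z$ has codimension 2, so the lift is an isomorphism everywhere. $\square$

## 2. The equations of a hyperkähler carpet

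Since $W_2=0$, every quadric containing $\tau$ contains $Y$. These quadrics are the coefficients of the even transvectants of order at least 4 of a ternary form with itself. We show that no further equation is needed.

**Theorem 2.1.** *If $d\ge5$, then $I(Y)$ is generated by quadrics.*

Let $Q$ be the ideal generated by $I(\tau)_2$. We use the description of $V^{\otimes m}$ by polynomials given in the proof of Theorem 1.4.

**Remark 2.1.1.** If $\Phi\in V^{\otimes m}$ vanishes to order 3 along a diagonal $p_i=p_j$, then its image in $S_m$ lies in $Q$. Indeed, it suffices to treat $m=2$. In that case $f^{\otimes2}$ has order at most 2 at a point of the diagonal whenever $f\in\tau$, so it kills $\Phi$.

*Proof of Theorem 2.1.* We must show that $\varepsilon:M=I(\tau)/Q\to W$ is injective. By Theorem 1.1, $M$ is generated by the irreducible representation $M_3$, and $\varepsilon$ identifies $M_3$ with $W_3$. By Lemma 1.5, it is enough to show that the multiplication $W_3\otimes V\to M_4$ kills
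$$H^0(N_2(3d-6))=\bigoplus_{i=2}^dS_{(4d-6-i,\,i)}.$$

Write $x$ for the first coordinate on $\mathbf C^2$, and $x_j=x(p_j)$. The $i$-th summand is generated by the polynomial $(x(v)-x(u))^i$. Let $G(p_1,\dots,p_4)$ have degree at most $d-2$ in each of $p_1,p_2,p_3$, and at most $d$ in $p_4$. By (1.4.3), the multiplication sends $G(u,u,u,v)$ to the class of $[123]^2G$.

*Step 1* ($i\ge3$). Take
$$G=(x_4-x_1)^j(x_4-x_2)^{i-j},\qquad j=\min(i,d-2).$$
Then $j\ge3$, and Remark 2.1.1 applies.

*Step 2* ($i=2$). Put $a=p_2-p_1$, $b=p_3-p_1$, $c=p_4-p_1$, and
$$\alpha=\det(b,c)\,x(a),\qquad\beta=\det(c,a)\,x(b),\qquad\gamma=\det(a,b)\,x(c).$$
Then $\alpha+\beta+\gamma=0$. We must show that $\gamma^2=[123]^2(x_4-x_1)^2$ is zero modulo $Q$.

The polynomial
$$\det(a-b,c)^2\,x(a-b)\,x(b)$$
vanishes to order 3 along $p_2=p_3$. Split it according to bidegree in $(a,b)$. Every piece has degree at most 4 in each point, so it lies in $V^{\otimes4}$. The piece of bidegree $(2,2)$ is $2\alpha\beta-\beta^2$. Each of the others vanishes to order 3 along $p_1=p_2$ or along $p_1=p_3$. Hence $\beta^2\equiv2\alpha\beta$ modulo $Q$.

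Permuting $a,b,c$ gives $\gamma^2\equiv2\alpha\gamma$ and $\gamma^2\equiv2\beta\gamma$. Adding these, we get $2\gamma^2\equiv-2\gamma^2$. $\square$

## 3. Smoothings of hyperkähler carpets

For the general theory of hyperkähler manifolds we refer to [D]. We write $q$ for the Beauville–Bogomolov form. If $X$ is of $K3^{[2]}$ type and $L$ is ample with $q(L)=2e$, then for $m\geq 1$ the bundle $L^m$ has no higher cohomology, and
$$h^0(L^m)=\binom{em^2+3}2.\tag{3.0.1}$$
This is the Hilbert function of the carpet.

**Definition 3.1.** Let $(X,L)$ be a polarized fourfold of $K3^{[2]}$ type with $q(L)=2d-2$. We call it *unigonal* if there are a Lagrangian fibration $\pi:X\to P$ and an effective divisor $\Theta$ such that:

- $L=\pi^*\mathcal O(d)\otimes\mathcal O(\Theta)$;
- $\Theta$ cuts a smooth curve of genus 2 on the general fiber.

Put $F=\pi^*\mathcal O(1)$. By (3.0.1), $\Theta$ is the fixed part of $|L|$, and $H^0(L)$ is identified with $V$. The Fujiki relation gives $2=L^2F^2=2q(L,F)^2$. So $q(L,F)=1$, and $L$ has divisibility 1.

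(3.2) Unigonal fourfolds exist for every $d\ge3$. We recall the standard example; compare [R].

Let $\Sigma$ be a K3 surface with $\operatorname{Pic}\Sigma=\mathbf ZH$ and $H^2=2$. Let $X\to|H|=P$ be the relative compactified Jacobian of sheaves with Euler characteristic 0. It is a fourfold of $K3^{[2]}$ type and Picard number 2. Let $\Theta$ be its theta divisor.

The map $(x,C)\mapsto\mathcal I_{x/C}\otimes\omega_C$ sends the universal curve $\mathcal C\subset\Sigma\times P$ birationally onto $\Theta$. Taking the determinant of cohomology shows that $\mathcal O(\Theta)$ pulls back to $H-2F$ on $\mathcal C$. Thus $\Theta+2F$ is nef. So is $F$, and therefore $L=\Theta+dF$ is ample for $d\ge3$.

Finally $q(\Theta,F)=1$, and
$$3q(\Theta)=\Theta^3F=\int_{\mathcal C}(H-2F)^2F=-6.$$
Hence $q(L)=2d-2$. These pairs have 19 moduli.

A deformation $(\mathcal X,\mathcal L)$ of a unigonal pair over a disc with parameter $t$ will be called *transverse* if $F$ does not extend to first order. Transverse deformations exist, because $L$ and $F$ cut out smooth hypersurfaces of the deformation space of $X$ with distinct tangent spaces.

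**Theorem 3.3.** *Let $(\mathcal X,\mathcal L)$ be a transverse deformation of a unigonal fourfold. For small $t\ne0$, the bundle $L_t$ embeds $X_t$ as a projectively normal variety. The limit of the homogeneous ideal of $X_t$ as $t\to0$ is $I(Y)$.*

We need some notation and two lemmas. Let $\mathcal V=H^0(\mathcal X,\mathcal L)$, taken over the germ of the disc. It is a free $\mathbf C\{t\}$-module with $\mathcal V/t\mathcal V=V$.

Let $u\in P$ be general, let $A=\pi^{-1}(u)$, and let $\mathcal J$ be the ideal of $A$ in $\mathcal X$. Choose affine coordinates $x_1,x_2$ on $P$ centered at $u$. There is an exact sequence
$$0\to\mathcal O_A\,t\to\mathcal J/\mathcal J^2\to\mathcal O_A\,x_1\oplus\mathcal O_A\,x_2\to0 .\tag{3.3.1}$$

**Lemma 3.4.** *The extension class of (3.3.1) is an isomorphism $T_u^*P\to H^1(\mathcal O_A)$.*

*Proof.* Let $\kappa\in H^1(T_X)$ be the Kodaira–Spencer class. The extension class is the restriction to $A$ of $d\pi(\kappa)\in H^1(\pi^*T_P)$. The obstruction to extending $F$ is the product of $d\pi(\kappa)$ with the pullback of $c_1(\mathcal O_P(1))$. So $d\pi(\kappa)\ne0$.

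By Matsushita's theorem [M], $R^1\pi_*\mathcal O_X\simeq\Omega_P$. Since $H^1(T_P)=0$, the group $H^1(\pi^*T_P)$ injects into $H^0(T_P\otimes\Omega_P)=\mathbf C\cdot\mathrm{id}$. Thus $d\pi(\kappa)$ is a nonzero multiple of the identity. $\square$

Write $A=\mathbf C^2/\Lambda$, with the origin chosen so that $C=\Theta\cap A$ is the divisor of an even theta function $\theta$. Then $\theta(z+\lambda)=e_\lambda(z)\theta(z)$, with $\log e_\lambda$ affine linear.

To a constant vector field $\partial$ attach the cocycle $\lambda\mapsto\partial\log e_\lambda$. This is the isomorphism $H^0(T_A)\simeq H^1(\mathcal O_A)$ given by the polarization. By Lemma 3.4, there are a basis $\partial_1,\partial_2$ of $H^0(T_A)$ and lifts $\tilde x_i$ of $x_i$ to the pullback of $\mathcal J/\mathcal J^2$ to $\mathbf C^2$, such that
$$\tilde x_i(z+\lambda)=\tilde x_i(z)-t\,\partial_i\log e_\lambda .$$

For a monomial $v(x_1,x_2)$ of degree $k$, put
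$$s_v=v(\tilde x_1+t\partial_1,\ \tilde x_2+t\partial_2)\,\theta,$$
where the derivatives act on $\theta$ only. This expression has the factor of automorphy $e_\lambda$. So it is a global section of $\mathcal J^k\mathcal L/\mathcal J^{k+1}\mathcal L$, and it reduces to $v\theta$ modulo $t$. Combinations of this kind are familiar from the theory of Baker–Akhiezer functions; see [N].

**Lemma 3.5.** *Each monomial $v\in V$, of degree $k$ say, has a lift $\sigma_v\in\mathcal V$ with the following property. If $k\le2$, then $\sigma_v$ is a section of $\mathcal J^k\mathcal L$ with leading term $s_v$. If $k\ge3$, it is a section of $\mathcal J^3\mathcal L$.*

*Proof.* Put $E_k=H^0(\mathcal L/\mathcal J^k\mathcal L)$. The bundles $\mathcal J^k\mathcal L/\mathcal J^{k+1}\mathcal L$ are successive extensions of copies of $\mathcal O_A(C)$, which has one section and no higher cohomology. So the maps $E_{k+1}\to E_k$ are onto, and there are exact sequences
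$$0\to E_k\xrightarrow{\ t\ }E_{k+1}\to\mathcal O_P/\mathfrak m_u^{k+1}\to0.$$
By Nakayama's lemma, $\mathcal V\to E_k$ is onto for $k\le3$.

Suppose $k\le2$, and take any lift of $v$ to $\mathcal V$. Its image in $E_{k+1}$ differs from $s_v$ by an element of $tE_k$, which we can remove by subtracting an element of $t\mathcal V$. For $k\ge3$, argue in the same way in $E_3$, with $0$ in place of $s_v$. $\square$

*Proof of Theorem 3.3.* Let $\mathcal I$ be the kernel of
$$\operatorname{Sym}\mathcal V\to\bigoplus_m H^0(\mathcal X,\mathcal L^m).$$
The quotient $\operatorname{Sym}\mathcal V/\mathcal I$ has no $t$-torsion, so it is flat over the disc. Let $I_0\subset S$ be the reduction of $\mathcal I$ modulo $t$. By (3.0.1) and Theorem 1.4,
$$\dim(S/I_0)_m\le h^0(L^m)=\dim(S/I(Y))_m.\tag{3.3.2}$$
It is enough to prove that $I_0\subset I(Y)$. For then the two ideals are equal, and equality holds in (3.3.2). This means that the section ring of the generic fiber is generated in degree 1, and hence so is that of $X_t$ for small $t\neq0$.

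*Step 1* (two points of $A$). The functions $\partial\theta$ restrict to the canonical forms of $C$. Choose the coordinate $x_1$ general, so that $\partial_1\theta|_C$ has a simple zero $z$. Then $\partial_1$ is tangent to $C$ at $z$, and
$$\theta(z)=\partial_1\theta(z)=0,\qquad\partial_2\theta(z)\ne0,\qquad\partial_1^2\theta(z)\ne0.$$
The same holds at $-z$. Since $\theta$ is even, the nonzero number
$$\mu=\partial_1^2\theta(z)/\partial_2\theta(z)$$
changes sign when $z$ is replaced by $-z$.

*Step 2* (two arcs). Along any section of $\mathcal X$ over the disc which passes through $z$, Lemma 3.5 gives
$$\sigma_{x_2}=t\,\partial_2\theta(z)+O(t^2),\qquad\sigma_{x_1^2}=t^2\,\partial_1^2\theta(z)+O(t^3).$$
It also shows that $\sigma_{x_1},\sigma_{x_1x_2},\sigma_{x_2^2}$ are $O(t^2)$, and that $\sigma_v=O(t^3)$ when $\deg v\ge3$.

Fix $c\in\mathbf C$. The differential of $\sigma_1$ along $A$ is nonzero at $z$, so we can choose the section so that $\sigma_1/\sigma_{x_2}$ tends to $c$. Trivialize $\mathcal V$ by the basis $(\sigma_v)$. The ratios $\sigma_v/\sigma_{x_2}$ then describe an arc
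$$f+tg+O(t^2)$$
in $V^*$, on which all elements of $\mathcal I$ vanish. Here
$$f=c\,\mathrm{ev}_u+\partial/\partial x_2|_u,$$
and $g$ is a functional of order at most 2 at $u$ with $g(x_1^2)=\mu$.

Starting from $-z$ we obtain a second arc $f+tg'+O(t^2)$, with the same $f$ and with $g'(x_1^2)=-\mu$.

*Step 3* (conclusion). Let $G_0+tG_1+\cdots$ be an element of $\mathcal I$. Evaluating it on the two arcs gives
$$G_0(f)=0,\qquad (dG_0)_f(g-g')=0.$$
We have $f=u^{d-1}w$, where $w$ lies on the line $x_1=0$. As $u$, $x_1$ and $c$ vary, the pairs $(u,w)$ fill a dense subset of $P\times P$. So $G_0\in I(\tau)$.

The tangent space $T_{u,w}$ consists of the elements of $u^{d-2}\operatorname{Sym}^2U$ which kill $x_1^2$. Since $(g-g')(x_1^2)=2\mu\neq0$, the vector $g-g'$ spans $u^{d-2}\operatorname{Sym}^2U$ modulo $T_{u,w}$. Therefore $\varepsilon(G_0)(u,w)=0$ on a dense set, and $G_0\in I(Y)$. $\square$

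(3.6) *Proof of the Corollary.* The moduli space of polarized fourfolds of $K3^{[2]}$ type with given square and divisibility 1 is irreducible (see [D]). Projective normality is an open condition, and among projectively normal varieties so is generation of the ideal by quadrics. The positive assertions therefore follow from (3.2) and Theorems 3.3 and 2.1.

The remaining cases are excluded as follows.

- If $q(L)=2$, an embedding would make $X$ a hypersurface in $\mathbf P^5$, contradicting $h^2(\mathcal O_X)=1$.
- If $q(L)=4$, projective normality and (3.0.1) show that $X$ lies on no quadric.
- If $q(L)=6$, they show that $X$ lies on $120-105=15$ independent quadrics and $680-435=245$ independent cubics. The quadrics generate at most $15\cdot15=225$ cubics. $\square$

## 4. The Hilbert scheme near the point of a hyperkähler carpet

**Theorem 4.1.** *The Hilbert scheme of $\mathbf P^N$ is smooth at $Y$, of dimension $(N+1)^2+19$. The normal space to the orbit of $Y$ is the $SL(U)$-module*
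$$H^0(P\times P,\mathcal I_\Delta^6(6,6))=\operatorname{Sym}^6\bigl(\textstyle\bigwedge^2U^*\bigr)$$
*of sextics on the dual plane.*

A first order deformation $\varphi\in\operatorname{Hom}(\mathcal I_Y,\mathcal O_Y)$ has a *branch section* $b(\varphi)$, defined as follows. On $\tau^\circ$ we have $\mathcal I_\tau^2/\mathcal I_\tau\mathcal I_Y=\omega^2$. Restrict $\varphi$ to $\mathcal I_\tau^2$ and reduce modulo nilpotents. This gives a section of $\omega^{-2}=\mathcal O(6,6)$, which extends to $P\times P$.

We show that $b(\varphi)$ vanishes to order 6 along $\Delta$, and that it determines $\varphi$ up to a projective motion. We begin with the surface $\Gamma$ of (1.6). Let $I_\Gamma$ be its ideal in the affine space of the forms $f_2,\dots,f_d$.

**Lemma 4.2.** *Let $\varphi\in\operatorname{Hom}(I_\Gamma,R)$. The reduction of $\varphi(D^2)$ modulo nilpotents lies in $\mathbf C[\xi]_{\ge6}$. If this reduction is zero, then $\varphi$ is induced by a vector field of the ambient space.*

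*Proof.* The elements $\varphi(D^2)$, as $\varphi$ varies, form a $GL_2$-stable ideal $\mathfrak a\subset R$.

*Step 1* ($\mathfrak a$ does not meet $D\,\mathbf C[\xi]_3$). Suppose that $\varphi(D^2)=Dh$, where $h\neq0$ is a cubic in $\xi$. The corresponding deformation of $\Gamma^\circ$ over $\mathbf C[t]/t^2$ embeds in $\widehat K$ with equation $D^2=tDh$, up to the sign of $t$. In particular $D^3=0$ on it.

On the chart $\xi_i\neq0$ of this deformation, write $f_3=c^{(i)}+t\,b_i$. By (1.6.3), the coefficients of $b_2-b_1$ are nonzero multiples of
$$Dh\,\xi_1^{-a}\xi_2^{-b},\qquad a+b=5,\quad a,b\ge1.$$
So these four cocycles vanish in $H^1(\mathcal O_{\Gamma^\circ})$. They have degree 2, and since $h\ne0$ at least one of them is nonzero in $H^1(D\,\mathcal O_{\Gamma^\circ})$. This contradicts Lemma 1.7.

*Step 2* ($\mathfrak a\subset R_{\ge6}$). By Step 1, it is enough to show that each irreducible summand of $R_{\le5}$ generates an ideal containing $D\,\mathbf C[\xi]_3$. By (1.6.1), these summands are spanned by the coefficients of
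$$1,\quad f_2,\quad f_3,\quad D,\quad D\xi,\quad f_2^2,\quad f_2f_3.$$
For the first five, use $f_2\cdot D\xi=f_3\cdot D=D\xi^3$.

For the last two, use the second transvectant
$$(g,h)_2=g_{11}h_{22}-2g_{12}h_{12}+g_{22}h_{11},$$
where subscripts denote derivatives in $y_1,y_2$. Substituting $f_2=y_1^2+Dy_2^2$ and $f_3=y_1^3+\frac32Dy_1y_2^2$, with $D^2=0$, we find
$$(f_2^2,f_3)_2=60\,Dy_1^3,\qquad(f_2f_3,f_2)_2=50\,Dy_1^3.$$
Both transvectants are therefore nonzero cubic covariants with coefficients in $R_7$. By (1.6.1), their coefficients span $D\,\mathbf C[\xi]_3$.

*Step 3.* Suppose that $\varphi(D^2)$ is nilpotent. By Steps 1 and 2 it lies in
$$D\,\bigl(\mathbf C[\xi]_2\oplus\mathbf C[\xi]_{\ge4}\bigr),$$
which is the ideal of $R$ generated by the partial derivatives of $D^2$. After subtracting a vector field, we may assume that $\varphi(D^2)=0$.

Since $\Gamma^\circ$ is étale over $\{D^2=0\}$, the map $\varphi$ is then given on $\Gamma^\circ$ by a unique vector field in the directions $f_3,\dots,f_d$. Its coefficients lie in $R$ by Lemma 1.7. $\square$

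**Lemma 4.3.** *If $\varphi\in\operatorname{Hom}(\mathcal I_Y,\mathcal O_Y)$ is locally induced by vector fields on $\mathbf P^N$, then it is induced by a global one.*

*Proof.* Let $v_i$ be local vector fields inducing $\varphi$. The differences $v_i-v_j$ are derivations of $\mathcal O_Y$. In characteristic zero, a derivation preserves the nilradical, extends to the normalization of the reduced scheme [Se], and preserves the conductor and its radical. So the $v_i-v_j$ define a cocycle of vector fields on $P\times P$ tangent to $\Delta$.

The sheaf of such vector fields has no $H^1$, because $H^1(T_{P\times P})=0$ and $H^0(T_{P\times P})$ surjects onto $H^0(\mathcal N_\Delta)$. Hence there are local vector fields $\eta_i$ tangent to $\Delta$ such that the sections $\nu^*v_i-d\nu(\eta_i)$ glue. They define a first order deformation $\nu_1$ of $\nu$. Locally $\nu_1$ differs from $\nu$ by automorphisms of the target, and of the source preserving $\Delta$. So its differential has constant rank 2 along $\Delta$.

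The map $\nu_1$ is given by sections $\nu^*s+t\,\psi(s)$, for $s\in V$, where $\psi:V\to H^0(\mathcal O(e,1))$ is linear. After changing $\varphi$ by a global vector field, we may assume that every $\psi(s)$ vanishes on $\Delta$. The image of $d\nu_1$ along $\Delta$ then contains the tangent bundle of $Z$, and so equals it.

It follows that if $s$ is singular at $u$, then $\psi(s)$ is singular at $(u,u)$. Thus $\delta\psi$ defines a map of bundles
$$(V\otimes\mathcal O_P)/N_2=U^*\otimes\mathcal O_P(d-1)\to\Omega_P(d).$$
This map is zero, since $H^0(\Omega_P(1))=0$. By (1.2), $\psi=0$.

We now have $\nu^*v_i=d\nu(\eta_i)$, so the $v_i$ preserve $\mathcal I_\tau$. Hence $\varphi$ takes values in $\nu_*\omega$ and kills $\mathcal I_\tau^2$. On $\tau^\circ$, the sheaf $\mathcal I_Y/\mathcal I_\tau^2$ is the dual of the last term of (1.4.1). Therefore $\varphi=0$ by (1.4.2). $\square$

*Proof of Theorem 4.1.* On a chart $\mathbf C^2\times\Gamma$, the branch section $b(\varphi)$ is the reduction of $\varphi(D^2)$. By Lemma 4.2 it lies in $H^0(\mathcal I_\Delta^6(6,6))$, which has dimension 28. By Lemmas 4.2 and 4.3, the kernel of $b$ is the tangent space to the orbit of $Y$. Since $PGL(U)$ fixes $Y$, we obtain
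$$h^0(\mathcal N_Y)\le\bigl((N+1)^2-1-8\bigr)+28=(N+1)^2+19.$$

By Theorem 3.3, $Y$ lies on a component of the Hilbert scheme whose general point is a polarized hyperkähler fourfold. That component has dimension
$$20+\dim PGL_{N+1}=(N+1)^2+19.$$
So equality holds throughout, the Hilbert scheme is smooth at $Y$, and $b$ maps onto the space of sextics. $\square$

**Corollary 4.4.** *The Hilbert points of $Y$ are polystable. In particular, a general polarized fourfold of $K3^{[2]}$ type, divisibility $1$ and square at least $4$ is Hilbert semistable. Near $Y$, the GIT quotient of the Hilbert scheme is analytically isomorphic to a neighborhood of the vertex in $\operatorname{Sym}^6\mathbf C^3/\!/SL_3$.*

*Proof.* An automorphism of $\mathbf P^N$ preserving $Y$ preserves $Z$, so the stabilizer of $Y$ is $PGL(U)$. Since $V$ is an irreducible $SL(U)$-module, this group lies in no proper parabolic subgroup. Polystability follows from Kempf's theorem [K], and semistability is an open condition. The last statement follows from Theorem 4.1 and Luna's slice theorem [L]. $\square$

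Thus, in every square $2d-2\geq4$, passing from the moduli space of polarized fourfolds to this quotient contracts the divisor of the pairs (3.2) to the single point $Y$. The singularity it produces is always the cone over the moduli space of plane sextics.
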